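# The cohomological dimension of infinite $p$-class field towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$, every number field has infinitely many cyclic extensions of degree $p$ whose $p$-class tower group has cohomological dimension $2$ or $3$. Every finite $p$-group is a direct factor of an infinite $p$-class tower group. For odd $p$, there are $p$-class tower groups with infinite centre and arbitrarily large finite cohomological dimension. For $p=3$, the dimensions of infinite tower groups are exactly $2,3,4,\dots,\infty$.

## 1. Introduction

Fix a prime $p$. For a number field $K$, let $G_K$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified at all places, including the archimedean ones. Golod and Shafarevich showed that $G_K$ can be infinite. Its abelianization is finite, so an infinite $G_K$ is not free, and $\operatorname{cd}G_K\in\{2,3,\dots,\infty\}$. We ask which values occur.

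### Previous results

Labute [La] and Schmidt [Sch] constructed tamely ramified Galois groups $G_S$ of cohomological dimension $2$. Feuerpfeil, Hamza and Lim [FHL] obtain such groups by adding two primes to a given set. These methods need $S\ne\emptyset$. Hajir, Maire and Ramakrishna [HMR1, Introduction] recorded that $\operatorname{cd}G_K$ had been determined only for finite $G_K$.

The best result since then is due to Vogel [Vo]. His computer-assisted proof gives $\operatorname{cd}G_K=2$ for $12\,451$ imaginary quadratic fields, with $p\in\{3,5,7\}$. To my knowledge, no example was known for any other prime, no infinite family of bounded degree was known, and no value other than $2$ was known to occur for an infinite tower.

For finite towers, Ozaki [Oz] proved that every finite $p$-group is some $G_K$. Effective versions are in [HMR2] and [Kim].

### New results

Put $\delta(k)=1$ if $\mu_p\subset k$, and $\delta(k)=0$ otherwise.

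**Theorem A.** *Let $p$ be any prime and $k$ any number field. There are infinitely many cyclic extensions $K/k$ of degree $p$ such that $G_K$ is infinite and*
$$\operatorname{cd}G_K=2+\delta(k).$$
*If $p$ is odd or $k$ is totally imaginary, then $\operatorname{Spec}\mathcal O_K$ is also a $K(\pi,1)$ for $p$. That is, $H^i(G_K,\mathbb F_p)\to H^i_{\text{ét}}(\operatorname{Spec}\mathcal O_K,\mathbb F_p)$ is an isomorphism for all $i$.*

**Theorem B.** *For every prime $p$ there is an infinite pro-$p$ group $G$ such that every extension of $G$ by a finite $p$-group is the $p$-class tower group of a totally real field. In particular, $G\times P$ is such a group for every finite $p$-group $P$.*

**Theorem C.** *Suppose that $p=3$ and $t\ge1$ is any integer, or that $p$ is odd and $t\ge200$ is a power of $p$. Then there are a number field $L$ and a central extension*
$$1\to\mathbb Z_p^{\,t-1}\to G_L\to H\to1,$$
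*where $H$ is open in a product of two $p$-class tower groups of cohomological dimension $2$. In particular, $\operatorname{cd}G_L=t+3$.*

A pro-$p$ group with torsion has infinite cohomological dimension, so we obtain the following.

**Corollary.** *The cohomological dimensions of infinite $3$-class tower groups are exactly $2,3,4,\dots,\infty$. For every odd $p$, the values $2$, $3$, $\infty$ and arbitrarily large finite values occur.*

I do not determine the full set of values for $p\ne3$. For $p=2$ the theorems give $3$ and $\infty$.

### Method

The starting point is an idea of Lee and Lim [LL]. They decide a property of an entire tame pro-$p$ group by examining its Heisenberg quotients. The Gras–Munnier theorem turns this into a Frobenius condition in a governing field. Free summands in the Galois module of units then allow Chebotarev's theorem to impose the condition.

They use this to prove finiteness. We use Heisenberg extensions to prescribe all the quadratic relations that we need (§2). We use surplus units to force commutation inside infinite groups (§§5–7).

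Absorbing tame ramification by base change, and the role of surplus ("Minkowski") units, come from [Oz] and [HMR2]. Killing commutators with decomposition groups is classical, and is used for finite towers in [Kim]. Section 3 adapts the graded method of Anick, Labute and Schmidt to generators of order $p$ and to dimension three.

## 2. Class field theory

### Notation

We write $H^i(G)=H^i(G,\mathbb F_p)$ and $h^i(G)=\dim H^i(G)$. A *character* is a continuous homomorphism to $\mathbb F_p$.

For a number field $k$, let $\mathcal G_k$ be its absolute Galois group, $E_k$ its unit group, $h_k$ its class number, and $t(k)$ its number of archimedean places. Put
$$V(k)=\{\alpha\in k^\times: p\mid v(\alpha)\text{ for all finite }v\}/k^{\times p}.$$
Then
$$\dim V(k)=h^1(G_k)+t(k)-1+\delta(k).\tag{1}$$
The governing field of $k$ is $k(\mu_p,V(k)^{1/p})$. Let $k^\sharp$ be its compositum with the maximal unramified elementary abelian $p$-extension of $k$.

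Fix a primitive $p$th root of unity $\zeta$. For $\alpha\in k^\times$, let $\kappa_\alpha\colon\mathcal G_k\to\mu_p$ be a Kummer cocycle. Using $\zeta$, we regard its restriction to $\mathcal G_{k(\mu_p)}$ as a character.

We write $\mathcal G_v$ for a decomposition group at $v$, $\sigma_v$ for a Frobenius element, and $U_v$ for the local units. A prime $q$ is *tame* if $Nq\equiv1\pmod p$. For such $q$, let $\tau_q$ be an inertia element that multiplies the $p$th root of a uniformizer by $\zeta$.

For a character $\eta$ of $\mathcal G_v$, put $(\eta,\alpha)_v=\operatorname{inv}_v(\eta\cup\kappa_\alpha)\in\mathbb F_p$. This equals $v(\alpha)\eta(\sigma_v)$ if $\eta$ is unramified. It equals $-\eta(\tau_v)\kappa_\alpha(\sigma_v)$ if $v$ is tame and $p\mid v(\alpha)$. At archimedean places, "unramified" means trivial.

We use the Gras–Munnier theorem [GM] in the following form.

**Lemma 2.1.** *Let $\eta_v$ be characters of the groups $\mathcal G_v$, almost all unramified. There is a character $\eta$ of $\mathcal G_k$ with $\eta-\eta_v$ unramified at every $v$ if and only if $\sum_v(\eta_v,\alpha)_v=0$ for all $\alpha\in V(k)$.*

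*Proof.* Put $U_v=k_v^\times$ for archimedean $v$. The kernel of the map from $\prod_vU_v/p$ to the idèle class group modulo $p$ is the image of $V(k)$. Now dualize. ∎

Suppose that $q\nmid p$ splits completely in $k^\sharp$. The lemma gives a character $\chi_q$, unramified outside $q$, with $\chi_q(\tau_q)=1$. It is unique up to $H^1(G_k)$. Reciprocity gives
$$\sum_{v\ne q}v(\beta)\chi_q(\sigma_v)=\kappa_\beta(\sigma_q)\qquad\text{if }\beta\in k^\times\text{ and }p\mid v_q(\beta).\tag{2}$$

### A pairing that detects relations

Let $S$ be a finite set of tame primes split completely in $k^\sharp$. Let $G_S$ be the Galois group of the maximal pro-$p$ extension unramified outside $S$. Take a normalized $2$-cocycle $\xi$ on $G_S$ and $\alpha\in V(k)$. Note that $\kappa_\alpha$ vanishes identically on $\mathcal G_q$ for $q\in S$.

The group $H^3(k,\mu_p)$ is detected at the real places, where $\xi$ vanishes. So $\xi\cup\kappa_\alpha=d\varepsilon$ for a cochain $\varepsilon$ on $\mathcal G_k$. For $v\notin S$, write $\xi|_{\mathcal G_v}=d\psi_v$ with $\psi_v$ an unramified cochain. Define
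$$\langle\xi,\alpha\rangle=\sum_{q\in S}\operatorname{inv}_q(\varepsilon)+\sum_{v\notin S}\operatorname{inv}_v(\varepsilon-\psi_v\cup\kappa_\alpha).$$

Each argument is a local cocycle. Almost all of them are unramified and contribute zero. The sum is independent of $\varepsilon$ by reciprocity, and independent of $\psi_v$ because $\alpha\in V(k)$. If $\xi=d\psi$ on $G_S$, the choices $\varepsilon=\psi\cup\kappa_\alpha$ and $\psi_v=\psi$ give zero. Thus $\langle\cdot,\alpha\rangle$ is a linear form on $H^2(G_S)$. It is compatible with enlarging $S$.

Fix a basis $\alpha_1,\dots,\alpha_m$ of $V(k)$ and cocycles $\kappa_{\alpha_j}$. For any tame $q$, define $f_q\in V(k)^\vee$ by $f_q(\alpha)=-\kappa_\alpha(\sigma_q)$.

**Lemma 2.2.**

(a) *If $\xi\in H^2(G_S)$ is locally trivial at $S$ and $\langle\xi,\alpha_j\rangle=0$ for all $j$, then $\xi=0$.*

(b) *Let $\widetilde G$ be the central extension of $G_k$ by $\mathbb F_p$ with class $\xi$. Let $T$ be any finite set of tame primes, and let $c_q\in\mathbb F_p$ for $q\in T$. The map $\mathcal G_k\to G_k$ has a lift to $\widetilde G$ that is unramified outside $T$ and sends each $\tau_q$ to $c_q$ if and only if $\langle\xi,\cdot\rangle=\sum_{q\in T}c_qf_q$.*

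*Proof.* Take $S=\emptyset$ in (b). In both cases $\xi$ is locally trivial everywhere, so $\xi=d\psi$ on $\mathcal G_k$ by the Hasse principle. With the appropriate sign convention for extensions, such cochains $\psi$ are exactly the lifts to the extension defined by $\xi$. Taking $\varepsilon=\psi\cup\kappa_\alpha$ gives
$$\langle\xi,\alpha\rangle=\sum_{v\notin S}(\psi-\psi_v,\alpha)_v.$$
Any two lifts differ by a character, so Lemma 2.1 gives (b). In case (a) it gives a lift unramified outside $S$, which splits the extension of $G_S$. ∎

### Choosing primes

**Proposition 2.3.** *Let $K/k$ be finite Galois, with $V(k)\to K^\times/K^{\times p}$ injective. Let $\Omega\supset Kk^\sharp$ be finite Galois over $k$ and abelian over $K(\mu_p)$. Suppose we are given*

- *elements $\gamma_1,\dots,\gamma_s\in\operatorname{Gal}(\Omega/k^\sharp)$;*
- *numbers $\ell_{ii'}\in\mathbb F_p$ for $i\ne i'$, with $\ell_{ii'}=\ell_{i'i}$ if $\delta(k)=1$;*
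- *numbers $c^j_{ii'}\in\mathbb F_p$ for $i>i'$ and $1\le j\le m$.*

*Then there are primes $q_1,\dots,q_s$, and choices of $\sigma_{q_i}$ and $\chi_i=\chi_{q_i}$, such that*
$$\sigma_{q_i}|_\Omega=\gamma_i,\qquad \chi_{i'}(\sigma_{q_i})=\ell_{ii'},\qquad\langle\chi_i\cup\chi_{i'},\alpha_j\rangle=c^j_{ii'}.$$
*The $q_i$ can be taken of degree one, above distinct rational primes outside any given finite set.*

*Proof.* We choose the primes in order, all unramified in $\Omega$. Suppose that $q_{i'}$ and $\chi_{i'}$ have been chosen for $i'<i$.

*Linking numbers.* Since $q_{i'}$ splits in $k^\sharp$, there is $\pi_{i'}\in k^\times$ whose valuation modulo $p$ is $1$ at $q_{i'}$ and $0$ elsewhere. If $\delta(k)=1$, choose it so that $\kappa_{\pi_{i'}}=\chi_{i'}$. There is $g_0\in\mathcal G_k$ extending $\gamma_i$ such that
$$\chi_{i'}(g_0)=\ell_{ii'},\qquad\kappa_{\pi_{i'}}(g_0)=\ell_{i'i}\qquad(i'<i).$$
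Indeed, ramification shows that each of the two families of characters is independent on $\mathcal G_\Omega$. If $\delta(k)=1$, the two sets of conditions coincide. If $\delta(k)=0$, the two families are jointly independent, since $\mathcal G_k$ acts trivially on the first and by a nontrivial scalar character on the second. By (2), a prime with Frobenius $g_0$ has the required linking numbers in both directions.

*Cup products.* The class $\chi_{i'}\cup\kappa_{\alpha_j}$ is locally trivial everywhere, so this cocycle equals $-d\varphi_{i'j}$ for some cochain $\varphi_{i'j}$. Take a finite Galois extension, containing $\Omega$, through which all these cochains and characters factor. Let $T$ consist of its ramified primes, the earlier $q_{i'}$, and the primes above $p$. Let $V^T$ be defined like $V(k)$, but with no condition at $T$.

As $g_0$ fixes $k^\sharp$, there are $y_v\in\mathbb F_p$ with
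$$\kappa_\beta(g_0)=\sum_{v\in T}v(\beta)y_v\qquad(\beta\in V^T).$$
Suppose that $q\notin T$ and that $\sigma_q$ agrees with $g_0$ on $\Omega((V^T)^{1/p})$. By (2), the vector $(\chi_q(\sigma_v)-y_v)_{v\in T}$ annihilates the kernel of $\mathbb F_p^T\to\operatorname{Cl}(k)/p$. After changing $\chi_q$ by an unramified character, we therefore have $\chi_q(\sigma_v)=y_v$ for all $v\in T$.

Compute the pairing using $\varepsilon=\chi_q\cup\varphi_{i'j}$. The terms at $T$ depend only on the $y_v$, and the terms outside $T\cup\{q\}$ vanish. Hence
$$\langle\chi_q\cup\chi_{i'},\alpha_j\rangle=C_{i'j}-\varphi_{i'j}(\sigma_q),$$
where $C_{i'j}$ does not depend on $q$.

On $\mathcal G_{K(\mu_p)}$ we have the Heisenberg rule
$$\varphi_{i'j}(gh)=\varphi_{i'j}(g)+\varphi_{i'j}(h)+\chi_{i'}(g)\kappa_{\alpha_j}(h).$$
Multiplying $g_0$ by $ghg^{-1}h^{-1}$, with $g,h\in\mathcal G_{K(\mu_p)}$, preserves all the earlier conditions. It changes $\varphi_{i'j}(g_0)$ by
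$$\chi_{i'}(g)\kappa_{\alpha_j}(h)-\chi_{i'}(h)\kappa_{\alpha_j}(g).$$
The characters $\chi_{i'}$ and $\kappa_{\alpha_j}$ are jointly independent on $\mathcal G_{K(\mu_p)}$, by ramification and the hypothesis on $K$. So all the values $\varphi_{i'j}(g_0)$ can be prescribed independently. Chebotarev's theorem now supplies $q_i$. ∎

### Ramification of order $p$

For any finite set $S$ of tame primes, let $\Gamma(k,S)$ be the quotient of $G_S$ by the relations $\tau_q^p=1$ for $q\in S$. In this group $\tau_q$ and $\sigma_q$ commute. For $K\supset k$, the group $\Gamma(K,S)$ is formed with the primes above $S$.

If $p\nmid h_k$, then $\Gamma(k,S)$ is generated by its inertia groups, and its Frattini quotient is
$$\operatorname{coker}\Big(E_k/p\to\bigoplus_{q\in S}U_q/p\Big).\tag{3}$$

**Lemma 2.4.**

(a) *Let $N$ be an open normal subgroup of $\Gamma(k,S)$ containing no $\tau_q$ with $q\in S$. Then $N=G_K$, where $K$ is its fixed field.*

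(b) *Let $K/k$ be Galois and unramified at $S$. Suppose that its group $W$ acts trivially on the Frattini quotient of $\Gamma(K,S)$, and that one of the following holds:*

- *$p\nmid|W|$;*
- *$p$ is odd, $W$ is dihedral of order twice a power of $p$, and each prime of $k$ with ramification index divisible by $p$ has norm $\equiv-1\pmod p$.*

*Then $\Gamma(K,S)\to\Gamma(k,S)$ is an isomorphism.*

(c) *The hypotheses of (b) hold if $K/k$ is cyclic of degree prime to $p$, the primes of $S$ are inert in $K$, and $p\nmid h_K$.*

*Proof.* (a) The field cut out by $\Gamma(k,S)$ is unramified over $K$. Conversely, the $p$-class tower of $K$ is a Galois pro-$p$ extension of $k$ with the same ramification indices as $K/k$.

(b) Let $\mathcal H$ be the Galois group over $k$ of the field cut out by $\Gamma'=\Gamma(K,S)$. Elements of $\mathcal H$ of order prime to $p$ act trivially on the Frattini quotient of $\Gamma'$, so they centralize $\Gamma'$.

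In the first case, Schur–Zassenhaus gives $\mathcal H=\Gamma'\times W$. In the second, lift two generating reflections to involutions. They generate a pro-dihedral group that centralizes $\Gamma'$. It meets $\Gamma'$ in a central pro-$p$ subgroup, which must be trivial. So again $\mathcal H=\Gamma'\times W$.

The fixed field of $W$ is a pro-$p$ extension of $k$. It is unramified outside $S$, because for odd $p$ a prime of norm $\equiv-1$ cannot ramify in a $p$-extension. Its ramification indices at $S$ divide $p$. It is therefore the field cut out by $\Gamma(k,S)$.

(c) Apply (3) to $K$. The Frobenius at $q$ generates $W$ and acts on the corresponding summand by $Nq\equiv1$. ∎

## 3. Good sets of primes

Put $m=\dim V(k)$ and
$$n=n(k)=1+\lceil\sqrt{m+1}\,\rceil,$$
so that $m\le n(n-2)$. Take $4n$ letters, divided into the sets $\mathcal U=\{u_i',u_i''\}$ and $\mathcal W=\{w_i',w_i''\}$, with $i\in\mathbb Z/n$. In the free associative $\mathbb F_p$-algebra on these letters, put
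$$a_i=u_i'+u_i'',\qquad b_i=w_i'+w_i'',\qquad a=\sum a_i,\qquad b=\sum b_i.$$
Define a linear form $L_x$ for each letter $x$, and quadratic elements $\Theta_1,\dots,\Theta_m$, as follows.

- **If $\delta(k)=0$:** put $L_{u_i'}=L_{u_i''}=b_i$ and $L_{w_i'}=L_{w_i''}=a_{i+1}$. The $\Theta_j$ are distinct commutators $[a_i,b_{i'}]$ with $i-i'\ne0,1$.
- **If $\delta(k)=1$:** put $L_u=b$ for $u\in\mathcal U$ and $L_w=a$ for $w\in\mathcal W$. The $\Theta_j$ are distinct commutators $[a_i,b_{i'}]$ with $i,i'\ne0$.

Order the letters. A set $S=\{q_x\}$ of $4n$ tame primes, split completely in $k^\sharp$, is *good* if the characters $\chi_x=\chi_{q_x}$ can be chosen so that
$$\sum_{x'\ne x}\chi_{x'}(\sigma_{q_x})\,x'=L_x,\qquad\sum_{x>x'}\langle\chi_x\cup\chi_{x'},\alpha_j\rangle\,[x,x']=\Theta_j$$
for all $x$ and $j$. The linking numbers are symmetric when $\delta(k)=1$. So Proposition 2.3 produces good sets, with any additional Frobenius conditions of the kind allowed there.

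**Proposition 3.1.** *Let $S$ be good. Put $\Lambda=\mathbb F_p[[\Gamma(k,S)]]$, $d=h^1(G_k)$ and $\delta=\delta(k)$. Write $x$ for $\tau_{q_x}-1\in\Lambda$, and put $M_x=\Lambda/\Lambda x^{p-1}$. There is an exact sequence*
$$0\to\Lambda^\delta\xrightarrow{\partial_3}\bigoplus_xM_x\oplus\Lambda^m\xrightarrow{\partial_2}\bigoplus_xM_x\oplus\Lambda^d\xrightarrow{\partial_1}\Lambda\to\mathbb F_p\to0.$$
*The components of $\partial_3$ in $\Lambda^m$ lie in the augmentation ideal $I$.*

*Proof.* Call the four modules $C_3,C_2,C_1,C_0$.

**Step 1: a presentation.** The $\chi_x$, together with a basis of $H^1(G_k)$, form a basis of $H^1(G_S)$. Choose a dual system of generators consisting of the $\tau_{q_x}$ and $d$ further elements. Let $G_S=\mathcal F/R$ be the resulting minimal presentation. Identify $\mathbb F_p[[\mathcal F]]$ with the noncommutative power series ring $P$ in the letters $x$ and variables $z_1,\dots,z_d$, the generators being $1+x$ and $1+z_i$.

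Lift a Frobenius at $q_x$ to $1+Y_x\in\mathcal F$, where $Y_x$ has linear part $L_x$. The local relator is
$$r_x=(1+Y_x)(1+x)(1+Y_x)^{-1}(1+x)^{-Nq_x}.$$
Under the duality $R/R^p[R,\mathcal F]\cong H^2(G_S)^\vee$, it corresponds to localization at $q_x$, up to a nonzero scalar.

Choose $\rho_j\in R$ corresponding to $\pm\langle\cdot,\alpha_j\rangle$. By Lemma 2.2(a), the $r_x$ and $\rho_j$ normally generate $R$. Cup products give the commutator coefficients of relators [NSW, (3.9.13)]. So, with a suitable sign, $g_j=\rho_j-1$ has no linear part and has quadratic part
$$\bar g_j=\Theta_j+(\text{commutators involving some }z_i)+(\text{squares of variables, if }p=2).$$
Thus $\Lambda$ is the quotient of $P$ by the closed ideal $\mathfrak r$ generated by the elements $x^p$, $[x,Y_x]$ and $g_j$.

**Step 2: the complex.** Let $e_y$ be the generator of $C_1$ attached to a variable $y$, and put $\partial_1e_y=y$. Each $f$ in the augmentation ideal $P^+$ is uniquely a sum $\sum_yf_y\,y$. Put $Df=\sum_yf_ye_y\in C_1$. Denote the generators of $C_2$ by $\mathbf r_x$ and $\mathbf s_j$, and set
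$$\partial_2\mathbf r_x=D[x,Y_x]=x\,DY_x-Y_xe_x,\qquad\partial_2\mathbf s_j=Dg_j.$$
The first element is killed by $x^{p-1}$, because $x^p=0$ and $x$ commutes with $Y_x$ in $\Lambda$. So $\partial_2$ is well defined.

The kernel of $P^+/\mathfrak rP^+\to\Lambda$ is generated as a left module by the defining relators. Dividing by the relators $x^p$ gives $C_1$. Hence the complex is exact at $C_1$ and $C_0$.

Suppose that $\delta=1$. The local invariants at $S$ of any class in $H^2(G_S)$ sum to zero. So $\prod r_x^{\nu_x}\in R^p[R,\mathcal F]$ for some exponents $\nu_x$ prime to $p$. The quadratic part of this product vanishes, and its coefficient of $[u,w]$ is $\pm(\nu_u-\nu_w)$. We may therefore take every $\nu_x=1$.

The map $r\mapsto D(r-1)$ is an $\mathcal F$-equivariant homomorphism $R\to C_1$, and it sends $r_x$ to $-\partial_2\mathbf r_x$. Hence $\sum\partial_2\mathbf r_x\in I\,\partial_2C_2$. We can thus define $\partial_3(1)$ to be an element of $\ker\partial_2$ congruent to $\sum\mathbf r_x$ modulo $IC_2$.

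**Step 3: the graded complex is exact.** Let $A$ be the graded algebra on the same variables with relators $x^p$, $[x,L_x]$ and $\bar g_j$. The same formulas define a graded complex $\bar C$ over $A$, with $\partial_3(1)=\sum\mathbf r_x$ if $\delta=1$. The generators of $\bar C_1$ have degree $1$, and those of $\bar C_2$ and $\bar C_3$ have degree $2$. As in Step 2, $\bar C$ is exact at $\bar C_1$ and $\bar C_0$.

Put
$$B_1=\mathbb F_p\langle\mathcal U\rangle/(u^p:u\in\mathcal U),\qquad B_2=\mathbb F_p\langle\mathcal W\rangle/(w^p:w\in\mathcal W),\qquad B=B_1\otimes B_2.$$
Let $I_1,I_2$ be the augmentation ideals of $B_1,B_2$. Sending each $z_i$ to zero defines a surjection $A\to B$. It comes from a surjection of graded restricted Lie algebras. Let $A'\subset A$ be the restricted enveloping algebra of the kernel.

Apply the Poincaré–Birkhoff–Witt theorem to an ordered basis that begins with a basis of this kernel and ends with $x$. It gives two facts:

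- $A$ and $A/Ax^{p-1}$ are free graded left $A'$-modules, whose reductions under $\mathbb F_p\otimes_{A'}-$ are $B$ and $B/Bx^{p-1}$;
- the left annihilator of $x^{p-1}$ in $A$ is $Ax$.

A map of free graded $A'$-modules whose reduction is injective is split injective. Apply this first to $\partial_3$, and then to the map that $\partial_2$ induces on its cokernel. It follows that we need only prove exactness at $\bar C_3$ and $\bar C_2$ after reduction to $B$. It is enough to do so after also projecting $\bar C_1$ onto the components $e_w$ with $w\in\mathcal W$.

The algebra $B_1$ has as a basis the words containing no $u^p$, and likewise for $B_2$. So right multiplication by the letters gives identifications
$$\bigoplus_uB/Bu^{p-1}=I_1\otimes B_2,\qquad\bigoplus_wB/Bw^{p-1}=B_1\otimes I_2.$$
The projected map $\partial_2$ becomes
$$(I_1\otimes B_2)\oplus(B_1\otimes I_2)\oplus B^m\longrightarrow I_1\otimes I_2\subset B_1\otimes I_2,$$
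$$\beta u\otimes\beta'\mapsto\beta u\otimes\beta'L_u,\qquad\beta\otimes\beta'w\mapsto-\beta L_w\otimes\beta'w,\qquad\mathbf s_j\mapsto a_i\otimes b_{i'},$$
where $\Theta_j=[a_i,b_{i'}]$. The other terms of $\bar g_j$ contribute nothing.

Put $J_i=B_1u_i'\oplus B_1u_i''$ and $J_i'=B_2w_i'\oplus B_2w_i''$. Then $I_1\otimes I_2$ is the direct sum of the blocks $J_i\otimes J'_{i'}$. Right multiplication by $a_i$ is injective on $B_1$, because $B_1(u_i')^{p-1}\cap B_1(u_i'')^{p-1}=0$. The same holds for $b_i$ on $B_2$.

If $\delta=0$, then $J_i\otimes B_2$ injects into block $(i,i)$, and $B_1\otimes J_i'$ injects into block $(i+1,i)$. The modules $B\mathbf s_j$ inject into distinct remaining blocks. So the map is injective.

If $\delta=1$, first omit the summand $B^m$. What remains, including $\partial_3$, is the tensor product of the two-term complexes
$$B_1\xrightarrow{\ \cdot a\ }I_1\qquad\text{and}\qquad B_2\xrightarrow{\ \cdot b\ }I_2.$$
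Both maps are injective, so the only homology is the cokernel $(I_1/B_1a)\otimes(I_2/B_2b)$. The $a_i$ with $i\ne0$ are $B_1$-independent in $I_1/B_1a$, and similarly for the $b_i$. Hence $B^m$ injects into this cokernel. This proves exactness.

**Step 4: lifting.** Filter $C$ by powers of $I$, with the degree shifts of Step 3. There is a surjection of complexes $\bar C\to\operatorname{gr}C$. We show by induction on the degree that $A\to\operatorname{gr}\Lambda$ is bijective. Assume this in degrees below $N$.

First, $A/Ax^{p-1}\to\operatorname{gr}M_x$ is bijective in degrees $j<N$. Indeed, suppose that $\lambda x^{p-1}\in I^j$ and that $\lambda$ has order less than $j-p+1$. The initial form of $\lambda$ annihilates $x^{p-1}$, so it lies in $Ax$. We can then raise the order of $\lambda$ without changing $\lambda x^{p-1}$. Repeating this proves the claim. Consequently $\bar C_1\to\operatorname{gr}C_1$ is bijective in degrees at most $N$.

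Now suppose that $\partial_1\bar c\in A_N$ maps to zero in $\operatorname{gr}_N\Lambda$, where $\bar c\in\bar C_1$ has degree $N$. Lift $\bar c$ to $c\in C_1$. After a correction of order greater than $N$, we have $\partial_1c=0$. So $c=\partial_2c'$ for some $c'\in C_2$.

If $c'$ has order less than $N$, a lift of its initial form to $\bar C_2$ is a cycle, hence a boundary by Step 3. We can therefore raise the order of $c'$ without changing $\partial_2c'$. Eventually $c'$ has order at least $N$. Then $\bar c\in\partial_2\bar C_2$, so $\partial_1\bar c=0$. This completes the induction.

Thus $\operatorname{gr}C=\bar C$ is exact. Since $C$ is complete, it is exact too. ∎

## 4. Proof of Theorem A

Let $S$ be good, and let $K/k$ be the cyclic extension cut out by $\sum_x\chi_x$. It is ramified exactly at $S$, so varying $S$ gives infinitely many fields. By Lemma 2.4(a), $G_K$ is a subgroup of index $p$ in $\Gamma(k,S)$. It is nontrivial because $|S|>1$.

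For each letter $x$ we have $\Lambda=\bigoplus_{i=0}^{p-1}\mathbb F_p[[G_K]]\,x^i$. So $M_x$ is free of rank $p-1$ over $\mathbb F_p[[G_K]]$. Proposition 3.1 is therefore a free resolution of length $2+\delta$. Hence $G_K$ is torsion-free and infinite. It is not free, since its abelianization is finite, so $2\le\operatorname{cd}G_K\le2+\delta$.

Suppose that $\delta=1$, and take $G_K$-coinvariants. Then $\Lambda$ becomes $\mathbb F_p[X]/(X^p)$ and $M_x$ becomes $\mathbb F_p[X]/(X^{p-1})$. The element $X^{p-1}$ is killed by $\partial_3$. So $h^3(G_K)\ge1$, and $\operatorname{cd}G_K=3$.

In both cases, the resolution and (1) give the Euler characteristic
$$\chi(G_K)=p(1-d+m-\delta)=p\,t(k)=t(K).\tag{4}$$
By (1) for $K$, this says that $h^2(G_K)-h^3(G_K)=\dim V(K)-\delta$. We have $h^3(G_K)\ge\delta$, and Lemma 2.2(a) gives $h^2(G_K)\le\dim V(K)$. Therefore
$$h^2(G_K)=\dim V(K),\qquad h^3(G_K)=\delta.\tag{5}$$

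Now let $p$ be odd or $k$ totally imaginary, and put $\mathcal X=\operatorname{Spec}\mathcal O_K$. Artin–Verdier duality [Mi, II.3] shows that $H^2(\mathcal X,\mathbb F_p)$ is dual to $\operatorname{Ext}^1_{\mathcal X}(\mathbb F_p,\mathbb G_m)=V(K)$. It also shows that $H^3(\mathcal X,\mathbb F_p)$ has dimension $\delta$ and that the higher groups vanish. The comparison map from $H^i(G_K)$ is always bijective for $i\le1$ and injective for $i=2$. By (5), it is bijective for $i=2$.

It remains to treat $i=3$ when $\delta=1$. The sheaf map $\mathbb F_p\to\mathbb G_m$ given by $\zeta$ induces the Kummer injection $H^1(\mathcal X,\mathbb F_p)\to V(K)$. By duality, each nonzero class in $H^1$ has nonzero cup product with some class in $H^2$. Both classes come from $G_K$. So the comparison map in degree $3$ is nonzero, and hence bijective by (5). ∎

## 5. Proof of Theorem B

Put $\lambda(k)=\dim V(k)-h^2(G_k)$. By Lemma 2.2(a), this is the dimension of the annihilator of $H^2(G_k)$ in $V(k)$.

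**Proposition 5.1.** *Let $G=G_k$ and $d=h^1(G)$, and suppose that $\lambda(k)\ge3d+1$. Let $\widetilde G$ be either $G$ or a central extension of $G$ by $\mathbb F_p$. Then $\widetilde G\cong G_{k'}$ for some cyclic extension $k'/k$ of degree $p$ in which all archimedean places split.*

*Proof.* First let $\widetilde G$ be a central extension, with class $\xi$. View $V(k)$ and $H^1(G)$ as spaces of characters of $\mathcal G_{k(\mu_p)}$. Choose a subspace $V'\subset V(k)$ of dimension $2d+1$ that annihilates $H^2(G)$ and meets $H^1(G)$ trivially. Fix a basis of its dual.

By Chebotarev's theorem, there are $d$ tame primes whose Frobenius elements generate $G$ and whose forms $f_q|_{V'}$ are the first $d$ basis vectors. Add one more prime to obtain a set $S_1$ with $\sum_{q\in S_1}f_q=\langle\xi,\cdot\rangle$. Lemma 2.2(b) gives a surjective lift $\rho_1\colon\mathcal G_k\to\widetilde G$, unramified outside $S_1$, with $\rho_1(\tau_q)=1\in\mathbb F_p$ for $q\in S_1$.

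A character of $\widetilde G$ that does not come from $G$ is ramified at $S_1$. So $V'$ also meets $\rho_1^*H^1(\widetilde G)$ trivially. We can therefore choose $d+1$ further primes whose Frobenius elements generate $\widetilde G$ under $\rho_1$, and whose forms $f_q|_{V'}$ are the remaining basis vectors. Add one more prime to obtain a set $S_2$, disjoint from $S_1$, with $\sum_{q\in S_2}f_q=\langle\xi,\cdot\rangle$. Let $\rho_2$ be the corresponding lift.

We obtain a surjection
$$(\rho_1,\rho_2)\colon\Gamma(k,S_1\cup S_2)\to\Pi=\widetilde G\times_G\widetilde G.$$
The $\tau_q$ with $q\in S_1$ map to the central element $(1,0)$, and those with $q\in S_2$ map to $(0,1)$. We claim that this map is an isomorphism. If not, it factors through a quotient $\Gamma'$ that is a central extension of $\Pi$ by a group of order $p$.

For $q\in S_2$, the commutator with $\tau_q$ in $\Gamma'$ defines a character of $\Pi$ that does not depend on $q$. It kills $(0,1)$ and every Frobenius element at $S_2$. These generate $\Pi$, so $\tau_q$ is central in $\Gamma'$. For $q\in S_1$, the analogous character kills $(1,0)$, $(0,1)$ and the Frobenius elements at $S_1$. So these $\tau_q$ are central too.

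The $\tau_q$ therefore generate a central elementary abelian subgroup $J$ of $\Gamma'$. The quotient $\Gamma'/J$ is unramified, so it equals $G$. Hence $|J|=p^3$.

Let $\theta$ be a character of $J$. By Lemma 2.2(b), the form $\sum\theta(\tau_q)f_q$ comes from $H^2(G)$, so it vanishes on $V'$. By our choices, $\theta(\tau_q)$ is then constant on $S_1$ and constant on $S_2$. This gives $|J|\le p^2$, a contradiction. The claim follows.

The diagonal copy of $\widetilde G$ is normal of index $p$ in $\Pi$ and contains no $\tau_q$. Lemma 2.4(a) gives $k'$.

For $\widetilde G=G$, use only $S_1$, with $\xi=0$. The same argument gives $\Gamma(k,S_1)=G\times\mathbb F_p$, and we take the subgroup $G\times0$. ∎

We now need an infinite tower with large $\lambda$. Let $M=\mathbb Q(\sqrt2)$ if $p$ is odd, and $M=\mathbb Q(\mu_7)^+$ if $p=2$. Then $h_M=1$, and $M/\mathbb Q$ is cyclic of degree prime to $p$.

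Choose a prime $\ell\equiv1\pmod{2p^r}$ inert in $M$. Let $k\subset\mathbb Q(\mu_\ell)$ be the totally real subfield of degree $p^r$. Exactly one place ramifies in the cyclic $p$-extension $kM/M$, so $p\nmid h_{kM}$. Likewise $p\nmid h_k$.

Also $M\not\subset k^\sharp$. Indeed, $k^\sharp/k(\mu_p)$ is a $p$-extension, and the prime that ramifies in $M$ is unramified in $k(\mu_p)$. So Proposition 2.3, with $\Omega=Mk^\sharp$, gives a good set $S$ for $k$ whose primes are inert in $kM$.

Let $K/k$ be the extension of §4, and put $G=G_K$. By Lemma 2.4, $G_{KM}\cong G$. Equations (1) and (5) give
$$\lambda(KM)=t(KM)-t(K)\ge p^{r+1}.$$
On the other hand, Schreier's inequality gives $h^1(G)\le p|S|=O(p^{r/2+1})$. So for large $r$, Proposition 5.1 applies to $KM$.

Any extension of $G$ by a finite $p$-group is a succession of central extensions by $\mathbb F_p$. The case $\widetilde G=G$ of the proposition multiplies $t$ by $p$ and keeps the group fixed. Before each central step, apply that case often enough. By (1), the inequality $\lambda\ge3h^1+1$ will then also hold after the central step. Theorem B follows by induction. ∎

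## 6. Making two infinite towers commute

From now on $p$ is odd. Let $k_2/k_0$ be a quadratic extension, let $k_1/k_0$ be a finite extension not containing $k_2$, and put $K=k_1k_2$. Let $\iota$ generate $\operatorname{Gal}(K/k_1)$. Put $E=E_K/p$, and let $E^-$ be its $(-1)$-eigenspace for $\iota$.

Let $S_2$ be a good set for $k_2$. Assume that its primes are unramified in $K$ and lie over distinct primes of $k_0$, all split in $k_2$. Let $\mathcal Q$ be the set of primes of $K$ above $S_2$. Then $\mathcal Q\cap\iota\mathcal Q=\emptyset$.

**Proposition 6.1.** *Assume that:*

(a) *$p\nmid h_K$, $\mu_p\not\subset K$, and $K\not\subset k_1(\mu_p)$;*

(b) *$\Gamma(K,S_2)\to\Gamma(k_2,S_2)$ is an isomorphism;*

(c) *the cokernel of $E^-\to\bigoplus_{Q\in\mathcal Q}U_Q/p$ has dimension at most $|S_2|$;*

(d) *above each $q\in S_2$ lie more than $4n(k_1)$ primes of $K$, all of the same residue degree.*

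*Then the conclusion of Theorem C holds with $t=t(k_0)$.*

*Proof.* **Step 1: a second good set.** The primes of $\mathcal Q$ lie over distinct primes $v$ of $k_1$, all split in $K$. Since $p\nmid h_{k_1}$, each such $v$ has an element $\pi_v$ whose valuation modulo $p$ is $1$ at $v$ and $0$ elsewhere.

Apply Proposition 2.3 over $k_1$, with $\Omega$ obtained from $Kk_1^\sharp$ by adjoining all the $\pi_v^{1/p}$. By (a), we may take each $\gamma_i$ nontrivial on $K$ and prescribe the values $\kappa_{\pi_v}(\gamma_i)$ freely. By (2), these values are the $\chi_i(\sigma_v)$. Using (d), we obtain a good set $S_1$ for $k_1$, inert in $K$, with the following property:

$(*)$ For each $q\in S_2$, the differences of the Frobenius classes of the primes $Q\mid q$ span the Frattini quotient of $\Gamma(k_1,S_1)$.

Put $\Gamma_i=\Gamma(k_i,S_i)$ and $\Gamma=\Gamma(K,S_1\cup S_2)$. Let $N_i\subset\Gamma$ be the closed normal subgroup generated by inertia above $S_i$. Then $\Gamma=N_1N_2$ by (a). By Lemma 2.4 and (b),
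$$\Gamma/N_2=\Gamma_1,\qquad\Gamma/N_1=\Gamma_2.$$
So $\Gamma\to\Gamma_1\times\Gamma_2$ is surjective, with kernel $Z=N_1\cap N_2$.

**Step 2: generators of $N_i$.** Put $\bar N_i=N_i/N_i^p[N_i,\Gamma]$. We claim that its surjection onto the Frattini quotient of $\Gamma_i$ is bijective. It suffices to show that $\dim\bar N_i\le|S_i|$. For $i=1$ this is clear, as the primes of $S_1$ are inert.

For $i=2$, the local reciprocity maps give a surjection $\bigoplus_{Q\in\mathcal Q}U_Q/p\to\bar N_2$. By (c), it is enough to show that it kills the image of $E^-$.

Let $\theta$ be a nonzero character of $\bar N_2$. It defines a central extension $\Gamma/\ker\theta$ of $\Gamma_1$ by $\mathbb F_p$, with a natural map $\rho\colon\mathcal G_K\to\Gamma/\ker\theta$. Lift $\iota$ to an element of $\mathcal G_{k_1}$ with trivial image in $\Gamma_1$. Then
$$\eta(g)=\rho(g)\,\rho(\iota^{-1}g\iota)^{-1}$$
is a character of $\mathcal G_K$, unramified outside $S_1\cup\mathcal Q\cup\iota\mathcal Q$. On inertia at $Q\in\mathcal Q$ it equals $\theta$. On inertia at $\iota Q$ it is the conjugate of $-\theta$.

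Let $\epsilon\in E^-$. It is a local $p$th power at $S_1$, because $\iota$ acts trivially on the local units modulo $p$ there. In the reciprocity law for $\eta$ and $\epsilon$, the terms at $Q$ and $\iota Q$ are equal. So
$$2\sum_{Q\in\mathcal Q}\theta(\operatorname{rec}_Q\epsilon)=0.$$
Since $p$ is odd, the claim follows. In particular, $Z$ maps to zero in both $\bar N_1$ and $\bar N_2$.

**Step 3: $[N_1,N_2]=1$.** Suppose not. Work modulo a subgroup of index $p$ in $[N_1,N_2]$ that is normal in $\Gamma$. The commutator is then a nonzero bimultiplicative pairing $N_1\times N_2\to\mathbb F_p$ with central values.

Conjugating $n_1\in N_1$ by an element of $N_1$ changes it by an element of $[N_1,N_1]$. Conjugating it by an element of $N_2$ changes it by a central element. Neither change affects the pairing. By symmetry, the pairing factors through $\bar N_1\times\bar N_2$. By Step 2, $Z$ is central in this quotient of $\Gamma$.

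Fix $q\in S_2$, and let $f$ be its residue degree in $K$. Each $Q\mid q$ has a decomposition group $g\mathcal G_qg^{-1}\cap\mathcal G_K$ with $g\in\mathcal G_{k_2}$. By (b), we can choose $g$ with trivial image in $\Gamma_2$. Let $x_Q\in N_2$ and $y_Q\in\Gamma$ be the images of $g\tau_qg^{-1}$ and $g\sigma_q^fg^{-1}$. They commute, and their images in $\Gamma_2$ do not depend on $Q$.

Write $y_Q=y_Q'y_Q''$ with $y_Q'\in N_1$ and $y_Q''\in N_2$. Modulo $Z$, both $x_Q$ and $y_Q''$ are independent of $Q$. So $[y_Q'',x_Q]$ is independent of $Q$. Since $[y_Q,x_Q]=1$, the commutator $[y_Q',x_Q]$ is independent of $Q$ too.

By $(*)$, the common class of the $x_Q$ in $\bar N_2$ pairs trivially with all of $\bar N_1$. As $q$ varies, these classes span $\bar N_2$. So the pairing is zero, a contradiction.

It follows that $Z$ is central in $\Gamma$. It is finitely generated, because $\Gamma$ is finitely generated and $\Gamma_1\times\Gamma_2$ is finitely presented.

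**Step 4: the rank of $Z$.** Let $K_i/k_i$ be the extensions of §4, and put $L_0=K_1K_2$. Lemma 2.4(a) gives a central extension
$$1\to Z\to G_{L_0}\to G_{K_1}\times G_{K_2}\to1.$$
All three tower groups have finite abelianization. The five-term homology sequence and the Künneth formula give
$$\operatorname{rank}Z=\operatorname{rank}\operatorname{coker}\Big(H_2(G_{L_0},\mathbb Z_p)\to H_2(G_{K_1},\mathbb Z_p)\oplus H_2(G_{K_2},\mathbb Z_p)\Big).$$

For any number field $M$ there is a surjection $E_M\otimes\mathbb Z_p\to H_2(G_M,\mathbb Z_p)$, compatible with norms. We recall its construction. By Tate's theorem that $H^2(\mathcal G_M,\mathbb Q_p/\mathbb Z_p)=0$, a normalized cocycle representing $\xi\in H^2(G_M,\mathbb Q_p/\mathbb Z_p)$ equals $d\psi$ on $\mathcal G_M$. With $\psi_v$ as in §2, attach to $\xi$ the homomorphism
$$\epsilon\mapsto\sum_v(\psi-\psi_v)(\operatorname{rec}_v\epsilon)\qquad(\epsilon\in E_M).$$
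If it vanishes, class field theory gives a global homomorphism with the same ramification as $\psi$, so $\xi=0$. By functoriality of local reciprocity, restriction of $\xi$ corresponds to composition with the norm. Dualizing gives the surjection.

For $M=K_i$, equation (4) shows that $H_2(G_{K_i},\mathbb Z_p)$ has rank $t(K_i)-1$. So the surjection is rationally an isomorphism. Hence $\operatorname{rank}Z$ is the rank of the cokernel of the norm map
$$E_{L_0}\to E_{K_1}\times E_{K_2}.$$

By Dirichlet's theorem, $\operatorname{Hom}(E_M,\mathbb R)$ is the space of conjugation-invariant real functions on the embeddings $M\to\mathbb C$, modulo constants. The transpose of the norm is pullback. Since $[L_0:K]=p^2$, the fields $K_1$ and $K_2$ are linearly disjoint over $k_0$. So the embeddings of $L_0$ are the pairs of embeddings of $K_1$ and $K_2$ that agree on $k_0$. A sum $f_1+f_2$ is constant on these pairs exactly when $f_1$ comes from $k_0$ and $f_2$ is its negative, up to a constant. Therefore $\operatorname{rank}Z=t(k_0)-1$.

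Choose an open subgroup of $G_{L_0}$ that meets the finite torsion subgroup of $Z$ trivially. It equals $G_L$ for an unramified extension $L/L_0$, and it has the required form. Cohomological dimension is additive in extensions of pro-$p$ groups of finite dimension with finite cohomology [Se, I.4.1, Proposition 22]. So $\operatorname{cd}G_L=(t-1)+2+2$. ∎

## 7. Proof of Theorem C

It remains to construct fields satisfying Proposition 6.1.

### 7.1. The case $p=3$

We use the counting theorem of Datskovsky and Wright [DW], in the form given in [BSW, Theorem 4]. Let $l$ be a number field and $T'$ a finite set of places containing the archimedean ones. For $\nu=2$ or $3$, prescribe at each place a set of étale algebras of degree $\nu$. At almost all places, this set must contain every algebra if $\nu=2$, and every algebra that is not totally ramified if $\nu=3$.

Count the degree $\nu$ extensions of $l$ with full symmetric Galois group and with these completions, weighted by $1/|\mathrm{Aut}|$, whose prime-to-$T'$ discriminant has norm at most $X$. The count is asymptotic to $cX\prod_vm_v$, where $c$ depends only on $l$ and $T'$. Here, summing over the allowed algebras,
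$$m_v=\sum\frac1{|\mathrm{Aut}|}\quad(v\in T'),\qquad m_v=\Big(1-\frac1{Nv}\Big)\sum\frac{|\mathrm{disc}|_v}{|\mathrm{Aut}|}\quad(v\notin T').$$

**Lemma 7.1.** *Let $T$ be a finite set of tame primes of $l$. Order by discriminant the quadratic extensions $l'/l$ with prescribed completions at finitely many places, including $T$ and the archimedean places. Assume that $T$ is unramified, and that exactly $s$ primes of $T$ and $u$ archimedean places split.*

*Call $l'$ bad if it has a nonzero character, unramified outside $T$, on which $\operatorname{Gal}(l'/l)$ acts by $-1$. The bad extensions have upper density at most $\frac12\,3^{s-u}$.*

*Proof.* A bad $l'$ is the quadratic resolvent of a cubic extension of $l$ that is not totally ramified at any prime outside $T$. We compare the local masses of these cubic extensions with those of their resolvents, taking $T'$ to consist of $T$ and the archimedean places.

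At a finite $v\notin T$ the discriminants agree. The masses agree too: the sum of $1/|\mathrm{Aut}|$ is $\frac12$ for a nonsplit resolvent, and $\frac16+\frac13$ for a split one. At a split archimedean place the ratio of masses is $\frac13$. At a split $v\in T$, the cubic algebras are $l_v^3$ and four cyclic fields, so the ratio is $(\frac16+\frac43)/\frac12=3$. At the other places of $T'$ the ratio is $1$.

Quadratic fields are counted with weight $\frac12$. So the average number of such cubic extensions per resolvent is $\frac12\,3^{s-u}$. ∎

*The base field.* For every $t\ge1$ there is a field $k_0$ with a real place, $t(k_0)=t$ and $3\nmid h_{k_0}$. For $t=1,2$, take $\mathbb Q$ and $\mathbb Q(\sqrt2)$. Given such a field with at least two real places, apply the lemma with $T=\emptyset$, letting either no real place or exactly one become complex. This replaces $t$ by $2t$ or $2t-1$, and leaves at least two real places. Every $t$ is reached in this way.

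In the same way, choose a quadratic extension $k_2/k_0$, split at the archimedean places, with $3\nmid h_{k_2}$. Choose a good set $S_2$ for $k_2$ lying over distinct split primes of $k_0$. Let $T$ be this set of primes of $k_0$, and fix $j$ with $2^jt>|T|$.

*The field $k_1$.* We build a tower of quadratic extensions $k_0=l_0\subset l_1\subset\cdots$, none containing $k_2$. In $l_{i+1}/l_i$ we require that:

- the archimedean places split, as do the primes ramified in $l_ik_2/l_i$;
- the primes above $T$ are inert if $i<j$, and split if $i\ge j$;
- neither $l_{i+1}$ nor its quadratic twist by $l_ik_2/l_i$ is bad for the primes above $T$.

At each step $u=2^it$, and $s$ is $0$ or $2^{i-j}|T|$. So $s<u$. Twisting multiplies discriminants by a constant, and carries our family to another family with the same $s$ and $u$. By Lemma 7.1, the last requirement excludes a set of upper density at most $\frac16+\frac16$. So the tower exists.

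Take $k_1=l_i$ with $i$ large, and put $K=k_1k_2$. At each step, decompose the characters of $l_{i+1}k_2$ unramified outside $T$ under $\operatorname{Gal}(l_{i+1}k_2/l_i)\cong(\mathbb Z/2)^2$. The two new eigenspaces vanish. By induction, every character of $K$ unramified outside $T$ comes from such a character of $k_2$.

*The hypotheses.* It follows that $3\nmid h_K$. The rest of (a) holds because $K$ has a real place. Condition (b) follows from Lemma 2.4(b), applied at each step.

By (3), the cokernel in (c) is dual to the minus part of the space of characters of $K$ unramified outside $T$. This is the same as the corresponding space for $k_2$. As $3\nmid h_{k_2}$, it has dimension at most $|S_2|$.

Finally, each $q\in S_2$ has $2^{i-j}$ primes above it, all of residue degree $2^j$, while $n(k_1)=O(2^{i/2})$. So (d) holds for large $i$. ∎

### 7.2. The case of odd $p$ and $t=p^r\ge200$

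We use Chevalley's formula. For a cyclic extension $M'/M$ of odd degree, with group $C$ and ramification indices $e_v$,
$$|\operatorname{Cl}(M')^C|=\frac{h_M\prod_ve_v}{|C|\,[E_M:E_M\cap NM'^\times]}.$$
If $C$ is a $p$-group and this number is prime to $p$, then $p\nmid h_{M'}$.

*The base field.* Let $M=\mathbb Q(\sqrt2,\sqrt3)$. Its three quadratic subfields have class number one, so $p\nmid h_M$. By Chebotarev's theorem, choose a prime $\ell\equiv1\pmod t$, split in $M$, at which none of their three fundamental units is a $p$th power. Let $k_0\subset\mathbb Q(\mu_\ell)$ have degree $t$, and put $F=k_0M$.

The three units lie in different eigenspaces for $\operatorname{Gal}(M/\mathbb Q)$. Their images modulo $p$th powers at the four primes above $\ell$ are therefore independent. So the unit index for $F/M$ is $t^3$, and $p\nmid h_F$.

Let $F_1,F_2,F_3$ be the quadratic extensions of $k_0$ in $F$, with sign characters $\psi_1,\psi_2,\psi_3$. Put $k_2=F_2$. The field $F$ is totally real, and $F/k_0$ is totally ramified above $2$.

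*A dihedral extension.* Let $e$ be a large power of $p$. There is $c\in\operatorname{Gal}(F(\mu_e)/k_0)$ that fixes $F_2$, is nontrivial on $F$, and inverts $\mu_e$. Since $e$ is odd, Kummer theory gives
$$\operatorname{Gal}\big(F(\mu_e,E_F^{1/e})/F(\mu_e)\big)=\operatorname{Hom}(E_F/e,\mu_e).$$
The subgroup fixed by $c$ consists of the homomorphisms supported on the $\psi_1$- and $\psi_3$-parts. The square of a lift of $c$ lies in this subgroup. By changing the lift, we can make the square any element of it. Choose the square to be trivial on the $\psi_1$-part and surjective on the $\psi_3$-part.

Let $\mathfrak l$ be a prime of $k_0$ with this lift as Frobenius. It is inert in $F_1$ and split in $F_2$, and $N\mathfrak l\equiv-1\pmod e$. All units of $F_1$ are $e$th powers modulo $\mathfrak l$. At a prime of $F$ above $\mathfrak l$, some unit of $F$ generates the multiplicative group of the residue field modulo $e$th powers.

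Class field theory gives a unique cyclic extension $k_1/F_1$ of degree $e$ ramified only at $\mathfrak l$, and it is totally ramified there. It is dihedral over $k_0$, because the Frobenius acts on its group by $N\mathfrak l\equiv-1$.

Put $K=k_1k_2$, $W=\operatorname{Gal}(K/k_2)$ and $C=\operatorname{Gal}(K/F)$. Then $W$ is dihedral of order $2e$. Exactly two primes ramify in $K/F$. The norm residue symbols and the product formula show that $E_F/(E_F\cap NK^\times)$ is cyclic of order $e$. So $p\nmid h_K$ by Chevalley's formula. Condition (a) follows, since $K$ is totally real and $K/k_1$ is ramified above $2$.

*Free summands in the units.* We have $E_F\cap NK^\times=NE_K$. Indeed, suppose that a unit $\epsilon$ equals $N\beta$. Then $(\beta)=\mathfrak a^{g-1}$ for an ideal $\mathfrak a$ and a generator $g$ of $C$. So $\epsilon^{h_K}\in NE_K$. Also $\epsilon^e\in NE_K$, and $h_K$ is prime to $e$.

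The $\psi_3$-part of $E_F/p$ has dimension $t$, and it embeds in $E=E_K/p$ because $\mu_p\not\subset K$. The norms from $E$ therefore span a subspace of it of dimension at least $t-1$. Put $s=4n(k_2)$. Since $t\ge200$,
$$2s\le8(2+\sqrt{2t})\le t-1.$$

Now let $c$ denote a reflection in $W$. On $E_F/p$, the $\psi_3$-part is where both $c$ and $\iota$ act by $-1$. So we can choose $\epsilon_1,\dots,\epsilon_{2s}\in E^-$ with $c\epsilon_i=-\epsilon_i$ and with linearly independent $C$-norms.

These elements generate a free $\mathbb F_p[C]$-module of rank $2s$, since the map $\mathbb F_p[C]^{2s}\to E$ is injective on the socle. As a $W$-module, it is a sum of $2s$ copies of $\mathbb F_p[W](1-c)$. This module is projective, hence injective, so it is a direct summand of $E$. It has no nonzero $W$-invariants.

For $1\le i\le s$, define a $W$-homomorphism $\theta_i\colon E\to\mathbb F_p[W]$ by
$$\theta_i(\epsilon_{2i-1})=1-c,\qquad\theta_i(\epsilon_{2i})=(1-c)g^{-1},$$
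and let it vanish on the other $\epsilon_j$ and on a fixed complement. The reflections $c$ and $gcg^{-1}$ generate $W$. So $(\theta_1,\dots,\theta_s)$ maps both $E$ and $E^-$ onto $I_W^{\oplus s}$, where $I_W$ is the augmentation ideal. Each $\theta_i$ kills $E^W$, and hence the units of $k_2$.

*The set $S_2$.* The coefficient of $1$ in $\theta_i$ is a linear form on $E$. By Kummer theory it defines $\gamma_i\in\operatorname{Gal}(K^\sharp/K(\mu_p))$, and $\gamma_i$ fixes $k_2^\sharp$. The map $V(k_2)\to K^\times/K^{\times p}$ is injective, as $K/k_2$ is Galois and $\mu_p\not\subset K$. So Proposition 2.3, with $\Omega=K^\sharp$, gives a good set $S_2=\{q_1,\dots,q_s\}$ with Frobenius elements $\gamma_i$. We take these primes of degree one, above distinct rational primes unramified in $K$.

Each $q_i$ splits completely in $K$. By equivariance, the map
$$E\to\bigoplus_{Q\mid q_i}U_Q/p\cong\mathbb F_p[W]$$
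is $\theta_i$. This proves (c).

By (3), the Frattini quotient of $\Gamma(K,S_2)$ is $\mathbb F_p^s$ with trivial $W$-action. The primes of $k_2$ above $\mathfrak l$ have norm $\equiv-1\pmod p$. So Lemma 2.4(b) gives (b).

Finally, each $q_i$ has $2e$ primes above it, while $n(k_1)=1+\lceil\sqrt{2et}\,\rceil$. So (d) holds for large $e$. This completes the proof of Theorem C. ∎
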